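\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
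\newcommand{\geo}{\mathrm{geo}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Periodic points on generic Wehler surfaces]{Galois groups of periodic points on generic Wehler K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In 1991, Silverman raised the problem of finding an open image theorem for the periodic points of an automorphism of a K3 surface. We prove such a theorem for the generic surface of degree $(2,2,2)$ in $(\bP^1)^3$ and the product of its three involutions. The Galois group has open image in the product of the symmetric groups on the cycles, and the points of each large period form one Galois orbit. We obtain a similar result, with alternating groups, for every word of positive entropy in the involutions that is neither a proper power nor conjugate to its inverse. Two arithmetic applications are given.
\end{abstract}

\maketitle

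\section{Introduction}

Let $f$ be a self-map of a variety over a field. The Galois group permutes the points of exact period $n$ and commutes with $f$. If these points form $r_n$ cycles, it therefore acts through the wreath product
\[W_n=(\bZ/n)^{r_n}\rtimes\Sym(r_n).\]
Bousch \cite{Bousch} showed that the image is all of $W_n$ for $z^2+c$ over $\bC(c)$. For $z^d+c$, see Morton \cite{Morton} and Schleicher \cite{Schleicher}. For the generic endomorphism of projective space, Fakhruddin \cite{Fak} proved transitivity, and Gorbovickis and Taflin \cite{GT} obtained the full group.

The arithmetic study of automorphisms of K3 surfaces began with Silverman \cite{Silverman}. One of the problems raised there is to find an analogue of Serre's open image theorem (see also \cite[\S 1]{survey}). Galois orbits of periodic points have been computed in examples, as in \cite{FGGL}. As far as we know, transitivity had not been proved for infinitely many periods in any family of K3 surfaces. In this paper we solve the generic form of the problem for surfaces of degree $(2,2,2)$.

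Let $k$ be a field of characteristic $0$, and let $\mathbf c=(c_{ijl})_{0\le i,j,l\le2}$ be independent indeterminates. The \textit{generic Wehler surface} is the K3 surface in $(\bP^1)^3$ over $k(\mathbf c)$ with affine equation
\[\sum c_{ijl}\,\xi_1^i\xi_2^j\xi_3^l=0.\]
The equation is quadratic in $\xi_i$, and exchanging the two roots gives an involution $\sigma_i$. So the free product $\Gamma=\langle\sigma_1\rangle*\langle\sigma_2\rangle*\langle\sigma_3\rangle$ acts on the surface; see \cite{CD} for background. An element of $\Gamma$ has positive entropy when its cyclically reduced word involves all three letters. We call such an element $f$ \textit{admissible} if it is neither a proper power nor conjugate to $f^{-1}$. Equivalently, $\langle f\rangle$ is its own normalizer in $\Gamma$. The simplest example is $\sigma_3\sigma_2\sigma_1$.

Fix an admissible $f$. Let $L_n$ be the extension of $k(\mathbf c)$ generated by the points whose exact period $m$ satisfies $3\le m\le n$. Then $\Gal(L_n/L_{n-1})$ is a subgroup of $W_n$. Write $(\bZ/n)^r_0$ for the group of vectors in $(\bZ/n)^r$ with coordinate sum $0$.

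\begin{theorem}\label{main}
For every admissible $f$ there is an $n_0=n_0(f)$ such that, for all $n\ge n_0$, the group $\Gal(L_n/L_{n-1})$ contains the commutator subgroup
\[W_n'=(\bZ/n)^{r_n}_0\rtimes\Alt(r_n).\]
In particular, the points of exact period $n$ on the generic Wehler surface form a single Galois orbit.
\end{theorem}

\begin{theorem}\label{standard}
Let $f=\sigma_3\sigma_2\sigma_1$. For all large $n$, the group $\Gal(L_n/L_{n-1})$ contains
\[W_n^0=(\bZ/n)^{r_n}_0\rtimes\Sym(r_n).\]
Hence the absolute Galois group of $k(\mathbf c)$ has open image in $\prod_{n\ge3}\Sym(r_n)$.
\end{theorem}

The number $r_n$ grows exponentially, while $W_n'$ and $W_n^0$ have index $2n$ and $n$ in $W_n$. We do not compute $n_0$, and we do not determine the image of the Galois group in $W_n/W_n^0=\bZ/n$. Silverman worked with individual surfaces in $\bP^2\times\bP^2$ over number fields, and the problem in that setting remains open.

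The proofs begin by specializing to a Kummer surface $E^2/\pm1$ with sixteen nodes, on which the periodic points are torsion points. The Galois group of the torsion points is much too small. The missing permutations come from the ramification that appears when the nodes are smoothed. Near a node the surface is approximately $Z^2=US+\eps$, where $S$ is determined by the past of an orbit and $U$ by its future. So an orbit that comes close to a node produces a branch point near $\eps=-US$. A loop around this point changes the sign of the future of the orbit relative to its past. Theorem \ref{flip} makes this precise, uniformly in the period, and identifies the resulting torsion point.

The rest of the proof consists of finding orbits whose branch point is separated from the other branch points. To pass from $L_{n-1}$ to $L_n$ we take the normal closure of a ramification element that is trivial on $L_{n-1}$. This is the disjoint ramification argument used for iterated preimages by Juul \cite[\S3]{Juul}. Perturbations of a quotient of a torus automorphism near its conical points were studied for trace maps on cubic surfaces by Cantat \cite{Cantat} and by Damanik and Gorodetski \cite{DG}, in order to prove hyperbolicity. We do not use their results.

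Section \ref{prelim} collects facts about wreath products, Kummer surfaces and lattices. Section \ref{monodromy} constructs the monodromy elements. Theorem \ref{main} is proved in Section \ref{generic}, and Theorem \ref{standard} in Section \ref{case}. Section \ref{applications} contains applications to Wehler surfaces over number fields and finite fields.

\section{Preliminaries}\label{prelim}

Throughout, $f$ is a fixed admissible element. Implied constants never depend on the period $n$ or on the periodic point under consideration.

\subsection{Wreath Products}

We use the following theorem of Jordan.

\begin{lemma}[{\cite[\S3.3]{DM}}]\label{jordan}
For each $m$ there is an $r_0$ with the following property. If a primitive group of degree $r\ge r_0$ has a nonidentity element moving at most $m$ points, then it contains $\Alt(r)$.
\end{lemma}

\begin{lemma}\label{wreath}
Let $r=r_n\ge7$, and let $G$ be a subgroup of $W_n$ whose image in $\Sym(r)$ contains $\Alt(r)$. Suppose some element of $G$ fixes one cycle pointwise and rotates another by one step. Then every normal subgroup of $G$ that lies in $W_n^0$ and has nontrivial image in $\Sym(r)$ contains $W_n'$.
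\end{lemma}

\begin{proof}
Let $D=G\cap(\bZ/n)^r$. Suppose that, for some prime $\ell\mid n$, every vector in $D$ is constant modulo $\ell$. On the subgroup of $G$ preserving each of two given cycles, the difference of the two rotations modulo $\ell$ is a homomorphism. It factors through $\Alt(r-2)$ or $\Sym(r-2)$. So either it is trivial, or $\ell=2$ and it is the sign of $\Sym(r-2)$. By conjugacy, the same alternative holds for all pairs of cycles. The first contradicts the hypothesis. The second is also impossible, since a lift of a transposition preserves three cycles and the three differences add up to $0$.

Hence the differences $v_i-v_j$ with $v\in D$ generate $\bZ/n$. Subtracting from $v$ its image under a suitable $3$-cycle gives a vector $w\in D$ supported on three coordinates, with $w_i=v_i-v_j$. For $l,m$ outside these three coordinates, $w-(i\,l\,m)w=w_i(e_i-e_l)$. It follows that $D\supseteq(\bZ/n)^r_0$.

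A normal subgroup as in the statement has image containing $\Alt(r)$. Its commutators with $(\bZ/n)^r_0$ include $(e_i-e_j)-(i\,l\,m)(e_i-e_j)=e_i-e_l$. So it contains $(\bZ/n)^r_0$, and therefore $W_n'$.
\end{proof}

\subsection{Kummer Surfaces}

Let $\cB\subset\bP^{26}$ be the open set of surfaces of degree $(2,2,2)$ whose three projections to $(\bP^1)^2$ are finite. The group $\Gamma$ acts on the universal surface over $\cB$.

For $\operatorname{Im}\tau>0$ let $E=\bC/(\bZ+\tau\bZ)$, and consider the map
\[E^2\to(\bP^1)^3,\qquad (P,Q)\mapsto(\wp(P),\wp(Q),\wp(P+Q)).\]
Its fibers are the orbits of $\pm1$. It is an immersion away from the group $V$ of $2$-torsion points, since there at least two of $P,Q,P+Q$ are not $2$-torsion. In local coordinates at a point of $V$ it is $(P,Q)\mapsto(P^2,Q^2,(P+Q)^2)$. So it embeds $X_\tau=E^2/\pm1$ as a surface with sixteen nodes, which we identify with the elements of $V$. The three projections are finite of degree two, so $X_\tau\in\cB$. Its equation $F_\tau$ is the summation polynomial of \cite{Semaev}.

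On $X_\tau$, the involutions $\sigma_1,\sigma_2,\sigma_3$ are induced by
\begin{equation}\label{matrices}
\begin{pmatrix}1&2\\0&-1\end{pmatrix},\qquad
\begin{pmatrix}-1&0\\2&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\end{equation}
These are the reflections in the sides of an ideal triangle. As is classical, they identify $\Gamma$ with $\{g\in\GL_2(\bZ):g\equiv1\bmod2\}/\pm1$. Thus $f$ is induced by a matrix $A\equiv1\bmod 2$ with eigenvalues $\lambda>1$ and $\pm\lambda^{-1}$. It fixes every node. For $\theta=\pm1$ we have $|\det(A^n-\theta)|=\lambda^n+O(1)$.

Choose real linear forms with $u\circ A=\lambda u$ and $s\circ A=\pm\lambda^{-1}s$, scaled so that $N=us$ is a nonzero integral quadratic form. Since $\lambda$ is irrational, $N$ has no nontrivial rational zero.

We identify $E^2$ with $\Mat_2(\bR)/\Mat_2(\bZ)$ by sending a matrix $y$ to the vector $y_\tau=y\binom1\tau$. Put
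\[\|y\|=\max(|u(y_\tau)|,|s(y_\tau)|),\]
and let $d$ be the induced metric on $X_\tau$. Torsion points correspond to rational matrices, and $V=\frac12\Mat_2(\bZ)/\Mat_2(\bZ)$. We use the same letter for a point of $E^2$ and its image in $X_\tau$. If $y$ is rational and nonzero, then $u(y_\tau)$ and $s(y_\tau)$ are nonzero. We call $y$ \textit{balanced} if
\[\lambda^{-1}<|u(y_\tau)/s(y_\tau)|\le\lambda.\]
Exactly one of the matrices $A^jy$ is balanced, and a balanced $y$ has $\|y\|^2\asymp|N(y_\tau)|$.

Near each node there are coordinates $(U,S,Z)$ on $(\bP^1)^3$ that restrict to $(u^2,s^2,us)$ on $X_\tau$. Let $F'$ be a form of degree $(2,2,2)$ that vanishes at no node, and consider the pencil $F_\tau=\eps F'$. Near a node, its total space is identified with the ambient threefold, and
\begin{equation}\label{eps}
\eps=\kappa\cdot(Z^2-US)
\end{equation}
for a nowhere vanishing holomorphic function $\kappa$. There $f$ is a holomorphic germ that preserves $\eps$ and is linear on the reduced cone $\eps=0$. Hence
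\begin{equation}\label{linear}
f^{\pm1}(U,S,Z)=(\lambda^{\pm2}U,\ \lambda^{\mp2}S,\ (\det A)Z)+O(|\eps|).
\end{equation}
Write $\kappa_\nu$ for the value of $\kappa$ at the node $\nu$.

\begin{lemma}\label{pencil}
The form $F'$ can be chosen so that $\kappa_0=1$ and $\kappa_\nu=-1$ for all $\nu\ne0$.
\end{lemma}

\begin{proof}
It suffices to show that the values of $F'$ at the nodes can be prescribed. The values of a binary quadratic form at the four points $\wp(E[2])$ satisfy one linear relation, which involves all four. After rescaling, these values form the functions on $E[2]$ with sum zero, that is, the span of the nontrivial characters. So the values of forms of degree $(2,2,2)$ at the nodes $(a,b)\in E[2]^2$ include the functions $\chi_1(a)\chi_2(b)\chi_3(a+b)$ with all $\chi_i\ne1$. Every character $\psi_1(a)\psi_2(b)$ is of this form: take $\chi_3\notin\{1,\psi_1,\psi_2\}$.
\end{proof}

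\subsection{Specialization of Periodic Points}

Let $P_n$ be the set of points of exact period $n$ on $X_\tau$. As a set of rational matrices modulo $\Mat_2(\bZ)$ and sign, it does not depend on $\tau$. A point $x\notin V$ fixed by $f^n$ satisfies $A^nx=\theta x$ in $E^2$ for a unique sign $\theta$, which we call its \textit{type}. There are $\det(A^n-\theta)^2$ solutions of this equation in $E^2$, so $\#P_n\sim\lambda^{2n}$.

Let $\cY_n$ be the closure, in the universal surface over $\cB$, of the set of points of exact period $n$ on the generic fiber.

\begin{lemma}\label{etale}
For $n\ge3$, the map $\cY_n\to\cB$ is finite and \'etale over a neighborhood of $X_\tau$, with fiber $P_n$.
\end{lemma}

\begin{proof}
The fixed scheme of $f^n$ is proper over $\cB$ and has finite fiber at $X_\tau$. So it is finite over a neighborhood. At a fixed point that is not a node, the eigenvalues of the derivative have absolute values $\lambda^{\pm n}$. Such a point deforms uniquely, and keeps its exact period. It remains to show that $\cY_n$ contains no node.

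Suppose it does. The map $\cY_n\to\cB$ is open there, because it is finite, $\cB$ is normal, and every component dominates. So a general pencil through $X_\tau$ has points of exact period $n$ arbitrarily near the node. By \eqref{linear}, the equations $U\circ f^{2m}=U$ and $S\circ f^{2m}=S$ define a smooth curve germ $C_m$ tangent to the $Z$-axis. On $C_1$ we have $U,S=O(Z^2)$ and $f^2(U,S,Z)=(U,S,Z')$ with $Z'=Z+O(Z^2)$. Since $f^2$ preserves $\eps$, equation \eqref{eps} gives
\[(Z'-Z)(2\kappa_\nu Z+O(Z^2))=0.\]
So $f^2$ fixes $C_1$ pointwise, and hence $C_n=C_1$. Every fixed point of $f^n$ near the node thus has period at most $2$, a contradiction.
\end{proof}

Let $\cG$ be the Galois group of $L_n/\bQ(\mathbf c)$, where $k=\bQ$. By Lemma \ref{etale} we may regard it as a group of permutations of $P_3\cup\dots\cup P_n$. Moving $\tau$ in the upper half plane does not change this identification. Let $\cG^\geo$ be the normal subgroup given by monodromy along loops in $\cB(\bC)$. It is contained in $\Gal(L_n/k(\mathbf c))$ for every $k$ of characteristic $0$.

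For a torsion point $x$, let $\Lambda(x)\subset\bQ^2$ be the lattice spanned by $\bZ^2$ and the columns of $x$. The index $[\Lambda(x):\bZ^2]$ tends to infinity with the period of $x$. Let $\cA$ be the group of maps
\[x\mapsto x\gamma+\nu,\qquad\gamma\in\GL_2(\hat\bZ),\quad\nu\in V.\]
These commute with $A$ and preserve types.

\begin{lemma}\label{affine}
Every element of $\cA$ acts as an element of $\cG$. If $\Lambda(x)=\Lambda(x')$, then $x'=x\gamma$ for some $\gamma\in\GL_2(\hat\bZ)$.
\end{lemma}

\begin{proof}
The Galois group acts on the torsion of the generic Weierstrass curve over $\bQ(g_2,g_3)$ through all of $\GL_2(\hat\bZ)$; see \cite[Chapter 6]{Lang}. Specializing to its Kummer surface gives the maps $x\mapsto x\gamma$. Translation by $\nu$ is induced by an element of the connected group $\PGL_2(\bC)^3$. A path from the identity to this element carries $X_\tau$ around a loop whose monodromy is the translation. The last assertion says that two generating pairs of a finite abelian group are equivalent under $\GL_2(\hat\bZ)$. This follows from the Smith normal form over each $\bZ_p$.
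\end{proof}

\subsection{Results on Lattices}

Define
\[\cO=\{R\in\Mat_2(\bZ):N\circ R=\pm N\},\qquad\cO_0=\{\pm A^j:j\in\bZ\}.\]
An element $R\in\cO$ has determinant $\pm1$ and permutes the eigenlines of $A$, so $RAR^{-1}=\pm A^{\pm1}$. Thus $\cO_0$ is normal in the group $\cO$. Since $f$ is admissible, reduction modulo $2$ embeds $\cO/\cO_0$ in $\GL_2(\F_2)$.

\begin{lemma}\label{congruence}
Let $M,M'$ range over a fixed finite set of integer matrices. The following hold for $n$ large and $\theta=\pm1$.
\begin{enumerate}
\item If $4(A^n-\theta)^{-1}(M-A^jM')$ is integral, then $M=\pm A^{j'}M'$ for some $j'\equiv j\bmod n$.
\item If $R\in\cO$ and $4(R-1)(A^n-\theta)^{-1}$ is integral, then $R=\pm A^{ln}$ for some $l\in\bZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Modulo $A^n-\theta$ we may replace $A^j$ by $\pm A^{j'}$ with $j'\equiv j\bmod n$ and $|j'|\le n/2$. A column $v$ of $M\mp A^{j'}M'$ has $N(v)=O(\lambda^{n/2})$. On the other hand, $|N|\ge|\det(A^n-\theta)|$ on the nonzero vectors of $(A^n-\theta)\bZ^2$. So $v=0$, which proves (1). For (2), write $R=A^jR_0$ with $R_0$ in a fixed finite set. Then $4(R_0-A^{-j})(A^n-\theta)^{-1}$ is integral. Transpose, and apply the argument for (1) to the transpose of $A$.
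\end{proof}

\begin{definition}
A torsion point $x\in E^2$ is \textit{asymmetric} if its stabilizer in $\cO$ lies in $\cO_0$. A point $x$ with $A^nx=\theta x$ is \textit{full} if $\Lambda(x)+\frac12\bZ^2=(A^n-\theta)^{-1}\bZ^2$.
\end{definition}

Asymmetry depends only on $\Lambda(x)$ and is preserved by $A$. Fullness says that $\Lambda(2x)=2(A^n-\theta)^{-1}\bZ^2$. So by Lemma \ref{affine}, the full points of a given type form one $\cA$-orbit.

\begin{lemma}\label{asymmetric}
Let $n$ be large and let $x\in P_n$ have type $\theta$.
\begin{enumerate}
\item There is a $\nu\in V$ such that $x+\nu$ is asymmetric.
\item If $\Lambda(x)\supseteq2(A^n-\theta)^{-1}\bZ^2$, we can also arrange that $\Lambda(x+\nu)\supseteq\frac12\bZ^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the group of maps $w\mapsto Rw+\nu$, with $R\in\cO$ and $\nu\in V$, that preserve the set $\cO_0x$. Let $\Theta$ be its quotient by $\cO_0$. Then $\Theta$ acts faithfully on $V$ by affine maps. If $R$ fixes $x+\nu$, then $w\mapsto R(w+\nu)+\nu$ fixes both $x$ and $\nu$. So for (1) it suffices to find a node with trivial stabilizer in $\Theta$.

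If translation by $\nu\ne0$ lies in $\Theta$, then $x+\nu=\pm A^jx$ and $A^{2j}x=x$. Since $4x\ne0$, we must have $j\equiv n/2\bmod n$, and only one $\nu$ is possible. If such a $\nu$ exists, it is fixed by all linear parts, so none of them has order $3$. In that case at most two elements of $\Theta$ have nontrivial linear part. If no such $\nu$ exists, $\Theta$ embeds in $\GL_2(\F_2)$. An element fixes at most four nodes if its linear part has order $2$, and one node if it has order $3$. In either case, at most $14$ of the $16$ nodes have a nontrivial stabilizer.

For (2), write $x=\gamma_1\diag(d_1,d_2)\gamma_2$ with $\gamma_i\in\GL_2(\bZ)$, and add $\frac12$ to each $d_i$ with odd denominator. This gives $\Lambda(x+\nu)\supseteq\frac12\bZ^2$. Also $\Lambda(x+\nu)\supseteq2\Lambda(x)\supseteq4(A^n-\theta)^{-1}\bZ^2$. So $x+\nu$ is asymmetric by Lemma \ref{congruence}(2).
\end{proof}

We write $|\cdot|$ for the Euclidean norm of a vector and for the operator norm of a matrix.

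\begin{lemma}\label{round}
For every lattice $\Lambda\subset\bR^2$, some $A^j\Lambda$ has a basis matrix $y$ with $|y|\,|y^{-1}|=O(1)$.
\end{lemma}

\begin{proof}
Scale $\Lambda$ to have covolume $1$, and let $v_j$ be a shortest vector of $A^j\Lambda$. Suppose $|v_j|^2<1/|A|$ for all $j\in\bZ$. Then $Av_j$ and $v_{j+1}$ are primitive vectors of $A^{j+1}\Lambda$ whose determinant has absolute value less than $1$. So $v_{j+1}=\pm Av_j$. This makes $A^jv_0$ bounded for $j\in\bZ$, which is impossible. Hence some $|v_j|\gg1$, and a reduced basis of that lattice has the required property.
\end{proof}

\begin{lemma}\label{far}
For $n$ large there is a full point $x^*$ of type $-1$ whose orbit stays at distance $\gg1$ from $V$.
\end{lemma}

\begin{proof}
Put $B=(A^n-1)/2$. By the Smith normal form, every matrix modulo $4$ has an integer lift whose determinant is a power of $2$ up to sign. Fix one such lift for each class, and let $M$ be the lift of $1-B$. Define
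\[x^*=\tfrac14+\tfrac12(A^n+1)^{-1}M,\]
where scalars denote multiples of the identity matrix. Then $M_1=(A^n+1)x^*=\frac12(B+1+M)$ is integral and congruent to $1$ modulo $2$. The span of the columns of $M_1$ and $B+1$ contains the columns of $M$. Since $\det M_1$ and $\det M$ are coprime, this span is $\bZ^2$. So $x^*$ is full.

Let $\pi_u,\pi_s$ be the projections onto the expanding and contracting eigenlines. For $0\le j\le n$,
\[A^jx^*=\tfrac14A^j+\tfrac12(A^{j-n}\pi_u+A^j\pi_s)M+o(1).\]
Suppose these points tend to a node along a sequence of pairs $(n,j)$ with $n\to\infty$. We may assume that $M$, and $A^n$ modulo $4$, are constant. If $j$ and $n-j$ both tend to infinity, the limit has order $4$, so it is not a node. If $j$ is constant, then $\frac14+\frac12\pi_sM$ is a node. This is impossible, because its forward orbit approaches points of order $4$. If $n-j$ is constant, the same argument applies to the backward orbit of $\frac14A^n+\frac12\pi_uM$.
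\end{proof}

\section{Monodromy near a Kummer Surface}\label{monodromy}

Fix $\tau$ and a pencil as in Lemma \ref{pencil}. Fix $\delta>0$ so small that the balls of radius $3\lambda\delta$ about the nodes in $E^2$ are embedded and disjoint, and map into the charts where \eqref{eps} and \eqref{linear} hold.

\begin{definition}
A \textit{passage} of a torsion point $x\notin V$ is a time $j$ at which $A^jx=\nu+y$ with $\nu\in V$, $y$ balanced, and $\|y\|<\delta$. Its \textit{value} is $\kappa_\nu N(y_\tau)^2$.
\end{definition}

If a rational matrix $y$ represents a point of $P_n$ of type $\theta$, we put
\[y^\flat=(A^n+\theta)^{-1}(A^n-\theta)y.\]
This depends on the matrix $y$, and not only on the point it represents.

\begin{theorem}\label{flip}
For each integer $C\ge1$ there is a $\rho_0>0$, independent of $n$, with the following property. Let $\Omega\subseteq P_3\cup\dots\cup P_n$ and let $0<|b|<\rho_0$. Call a passage of a point of $\Omega$ \emph{selected} if its value $b'$ satisfies $|b'-b|\le|b|/4C$. Suppose that the values $b'$ of all other passages of points of $\Omega$ satisfy
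\[|b'|\ge|b|/C\qquad\text{and}\qquad|b'-b|\ge|b|/C,\]
and that at most $C$ distinct such values have $|b'|\le4|b|$. Then there is a $g\in\cG^\geo$ such that:
\begin{enumerate}
\item $g$ fixes every point of $\Omega$ that has no selected passage;
\item if a matrix $y$ represents a point of $\Omega\cap P_n$ whose only selected passage modulo $n$ is at a time $j$ with $\|A^jy\|<\delta$, then $g(y)=y^\flat$.
\end{enumerate}
\end{theorem}

We first set up notation and prove two lemmas. Let $\rho$ be small. Let $\eps(t)$, $0\le t\le1$, be a loop based at $0$ in the disc $|\eps|\le\rho$, along which the covers $\cY_3,\dots,\cY_n$ are finite and \'etale. Let $x\in\Omega$, put $x_j=A^jx\in E^2$, and let $p_j=p_j(t)$ be the continuation of $x_j$ along the loop.

Let $\dist$ be a Riemannian distance on $(\bP^1)^3$. Every point $p$ of a member of the pencil with $|\eps|\le\rho$ lies within $C_0\rho^{1/2}$ of $X_\tau$, for a constant $C_0$. (Near a node, replace $Z$ by the nearest square root of $US$.) Call any point of $X_\tau$ within this distance a \textit{shadow} of $p$. The maps $f^{\pm1}$ are Lipschitz on the total space of the pencil over a small closed disc. Also $d\ll\dist^{1/2}$ on $X_\tau$, as one sees from the coordinates $(u^2,s^2,us)$. So there is a constant $C_1$ such that $h=C_1\rho^{1/4}$ has two properties:
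\begin{itemize}
\item if $\dist(p,p')\le\rho^{1/2}$, then any shadows $q,q'$ of $p,p'$ satisfy $d(q,q')\le h$;
\item any shadows $q,q'$ of $p,f^{\pm1}(p)$ satisfy $d(A^{\pm1}q,q')\le h$.
\end{itemize}

A \textit{visit} is a maximal interval of times $j$ for which $x_j$ lies within $\delta$ of a node. During a visit, let $(u_j,s_j)$ be the coordinates of $x_j$ centered at that node. The number $|u_js_j|$ is constant and nonzero, and the visit is finite. Call the visit \textit{deep} if $|u_js_j|<h$. At the last time of a deep visit,
\begin{equation}\label{exit}
|u_j|\ge\delta/\lambda,\qquad|s_j|\le\lambda h/\delta,
\end{equation}
and the same holds at the first time with $u$ and $s$ exchanged. So a deep visit contains exactly one passage. Outside the deep visits, $x_j$ is at distance at least $\sqrt h$ from $V$.

Choose shadows $q_j$ of the $p_j$, periodically in $j$. Outside the deep visits put $D_j=d(q_j,x_j)$. During a deep visit put
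\[D_j=\max\Big(\min_\pm|u(q_j)\pm u_j|,\ \min_\pm|s(q_j)\pm s_j|\Big),\]
with $D_j=\infty$ if $q_j$ is not within $2\delta$ of the node. The two signs are chosen independently.

\begin{lemma}\label{shadow}
Let $K=(1+2/\delta)/(1-\lambda^{-1})$. If $\rho$ is small, then $D_j\le Kh$ for all $j$ and all $t$.
\end{lemma}

\begin{proof}
At $t=0$ we may take $q_j=x_j$. A sufficiently small change in $t$, or a change of shadows, changes each $D_j$ by at most $h$. So it suffices to show that if all $D_j\le(K+1)h$, then all $D_j\le Kh$.

Assume the weaker bound. Let $j$ lie outside the deep visits, or be the first or last time of one. By \eqref{exit} we have $d(q_j,x_j)=O(h)$, while $x_j$ is at distance at least $\sqrt h$ from $V$. So $q_j$ has a unique lift $x_j+e_j$ to $E^2$ with $e_j=O(h)$. Put $\alpha_j=|s(e_j)|$ outside the deep visits, and $\alpha_j=\min_\pm|s(q_j)\pm s_j|$ during them.

If $j$ and $j+1$ lie in the same deep visit, then $\alpha_{j+1}\le\lambda^{-1}\alpha_j+h$. Otherwise $e_j$ and $e_{j+1}$ are both defined, and uniqueness of the lift gives $\|e_{j+1}-Ae_j\|\le h$. In this case $\alpha_{j+1}\le|s(e_{j+1})|$, and $|s(e_j)|\le\alpha_j+2\lambda h/\delta$ by \eqref{exit}. So for every $j$,
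\[\alpha_{j+1}\le\lambda^{-1}\alpha_j+(1+2/\delta)h.\]
The sequence $(\alpha_j)_{j\in\bZ}$ is bounded, so $\alpha_j\le Kh$. The same argument with $f^{-1}$ bounds the error in $u$.
\end{proof}

\begin{lemma}\label{local}
Suppose a deep visit to the node $\nu$ has its passage at time $0$, with value $b'$. Then the coordinates of $p_0(t)$ satisfy
\begin{gather}
U=u_0^2(1+O(h))+O(|\eps|),\qquad S=s_0^2(1+O(h))+O(|\eps|),\label{US}\\
\kappa_\nu Z^2=b'+\eps+O\big(h(|b'|+\rho)\big).\label{Z}
\end{gather}
\end{lemma}

\begin{proof}
Let $J$ be the last time of the visit. Lemma \ref{shadow} and \eqref{exit} give $U(p_J)=u_J^2(1+O(h))$. By \eqref{linear}, $U(p_j)=\lambda^{-2}U(p_{j+1})+O(|\eps|)$ for $0\le j<J$. Summing a geometric series gives the formula for $U$. The formula for $S$ is obtained in the same way from the first time of the visit.

Since $|u_0|^2\asymp|s_0|^2\asymp|b'|^{1/2}<h$, we get $US=(u_0s_0)^2+O(h(|b'|+\rho))$. By \eqref{eps}, all three coordinates of $p_0$ are $O(h)$, so $\kappa(p_0)=\kappa_\nu+O(h)$. Substituting in \eqref{eps} gives \eqref{Z}.
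\end{proof}

\begin{proof}[Proof of Theorem \ref{flip}]
Put $\rho=2|b|$. Take $C+1$ circular arcs from $0$ to $-b$ in the disc $|\eps|\le|b|$, of fixed distinct shapes. Away from their endpoints they are separated by $\gg_C|b|$. So one of them stays at distance $\gg_C|b|$ from $-b'$ for every unselected value $b'$. Follow this arc to the circle of radius $|b|/2C$ about $-b$, go once around the circle, and return. Perturb the loop slightly to avoid the finitely many members of the pencil over which some $\cY_m$, $3\le m\le n$, is not finite and \'etale. For the value $b'$ of every passage, we then have
\begin{equation}\label{margin}
|b'+\eps(t)|\gg_C|b'|+\rho.
\end{equation}
The winding number $w$ of the loop about $-b'$ is $1$ if the passage is selected, and $0$ otherwise. Let $g$ be the monodromy of the loop.

Let $x\in\Omega$, and consider a deep visit, with its passage at time $0$. If $\rho_0$ is small, \eqref{Z} and \eqref{margin} show that $Z$ returns at $t=1$ to $(-1)^wu_0s_0(1+O_C(h))$. At $t=1$ we have $\eps=0$. So by \eqref{US}, the point $p_0(1)\in X_\tau$ has a lift with coordinates
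\begin{equation}\label{end}
\big(u_0(1+O(h)),\ (-1)^ws_0(1+O(h))\big).
\end{equation}
At $t=1$ take $q_j=p_j(1)$, which is the orbit of $g(x)$. The errors $e_j$ from the proof of Lemma \ref{shadow} now satisfy $e_{j+1}=Ae_j$ exactly between deep visits. If $w=0$, the orbit of the lift \eqref{end} stays within $O(h)$ of $x_j$ throughout the visit. So the sequence $e_j$ and its recursion extend across that visit. If $x$ has no selected passage, we obtain a bounded two-sided orbit $(e_j)$ of $A$. It must be zero, which proves (1).

For (2), we may assume that $j=0$, since $g$ commutes with $f$. The selected visit is deep, because $|b|^{1/2}$ is much smaller than $h$. Let $y'$ be the small matrix with coordinates \eqref{end}, where now $w=1$. At the last time of the visit, the lift near $x_j$ is the one on the orbit of $y'$. At the first time, it is the one on the orbit of $-y'$. So $e_j=A^j(y'-y)$ from the last time of this visit until the first time of the next selected one. That visit has its passage at time $n$, where $x_n=\theta y$. At its first time we therefore also have $e_j=A^{j-n}\theta(-y'-y)$. Hence
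\[A^n(y'-y)=-\theta(y'+y),\]
which says that $y'=y^\flat$.
\end{proof}

We apply Theorem \ref{flip} in two ways. The first gives elements that move few cycles and do not affect lower periods.

\begin{proposition}\label{small}
Let $M_0$ be a nonzero integer matrix, and let $\cM$ be the set of integer matrices $M$ with $N\circ M=\pm N\circ M_0$. Then $\cM$ consists of finitely many $\cO_0$-orbits, say $e$. For $n$ large there is a $t\in\cG^\geo$ that exchanges
\[(A^n-1)^{-1}M\quad\text{and}\quad(A^n+1)^{-1}M\qquad(M\in\cM)\]
and fixes all other points of $P_3\cup\dots\cup P_n$. These exchanged points lie in $P_n$. The element $t$ lies in $W_n^0$ and acts on the $n$-cycles as a product of $e$ disjoint transpositions.
\end{proposition}

\begin{proof}
Take $\tau$ transcendental. Any nonzero integer matrix $M$ can be balanced by a power of $A$ without changing $|N(M_\tau)|$. So those with $N(M_\tau)$ bounded form finitely many $\cO_0$-orbits. This proves the first assertion, and shows that $|N(M_\tau)|\gg1$.

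Let $\Omega=P_3\cup\dots\cup P_n$ and $b=\lambda^{-2n}N((M_0)_\tau)^2$. At a passage $\nu+y$ of a point of $P_m$ of type $\theta$, the matrix $M=(A^m-\theta)y$ is integral and nonzero. The value of the passage is
\[b'=\kappa_\nu N(M_\tau)^2/\det(A^m-\theta)^2.\]
If $|b'|\le4|b|$, then $n-m=O(1)$ and $N(M_\tau)$ lies in a fixed finite set. So there are boundedly many such values, and each satisfies
\[\lambda^{2n}b'=\kappa_\nu\lambda^{2(n-m)}N(M_\tau)^2+o(1).\]
The main term lies in a fixed finite set of nonzero numbers. Suppose it equals $N((M_0)_\tau)^2$. Since $\tau$ is transcendental, this forces $\kappa_\nu=1$ and $\lambda^{n-m}N\circ M=\pm N\circ M_0$. No positive power of $\lambda$ is rational. So equality holds exactly when $\nu=0$, $m=n$ and $M\in\cM$. Thus Theorem \ref{flip} applies, with $C$ independent of $n$, and these are the selected passages. Let $t$ be the element it provides.

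Let $M,M'\in\cM$. By Lemma \ref{congruence}(1), the matrices $(A^n-\theta)^{-1}M$ and $(A^n-\theta)^{-1}M'$ give the same point of $X_\tau$ only if $M'=\pm A^{ln}M$ for some $l$. So these points have exact period $n$ and form $e$ cycles of each type. For the same reason, $y=(A^n-\theta)^{-1}M$ has exactly one selected passage modulo $n$. It occurs at the time $j$ at which $A^jy$ is balanced, and there $\|A^jy\|\ll\lambda^{-n/2}$. So $t(y)=y^\flat=(A^n+\theta)^{-1}M$. An involution exchanging two cycles has coordinate sum zero, so $t\in W_n^0$.
\end{proof}

The second application concerns an arbitrary asymmetric point.

\begin{proposition}\label{reduce}
Let $n$ be large and let $x\in P_n$ be asymmetric. There are a basis matrix $y$ of $\Lambda(x)$ and an element $g\in\cG^\geo$ such that $g(y)=y^\flat$ and $g(x^*)=x^*$.
\end{proposition}

\begin{proof}
Since $\cG$ commutes with $f$, we may replace $x$ by any $A^jx$. So by Lemma \ref{round} we may assume that $\Lambda(x)$ has a basis matrix $y$ with $|y|\,|y^{-1}|=O(1)$. Then $\eta=|y|\asymp[\Lambda(x):\bZ^2]^{-1/2}$ tends to $0$ as $n\to\infty$. The point $y$ lies in $P_n$ and is asymmetric. The matrix $y^{-1}$ is integral, because $\Lambda(x)\supseteq\bZ^2$.

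The estimates that follow are uniform for $|\tau-i|\le1/2$. We have $|u(y_\tau)|\asymp|s(y_\tau)|\asymp\eta$. So $A^{j_0}y$ is balanced for some $j_0=O(1)$. This is a passage at the node $0$, with value $b=N(y_\tau)^2$, and $|b|\asymp\eta^4$.

Consider any passage $A^jy\equiv\nu+y'$ with value $|b'|\le4|b|$, and put $R=y'y^{-1}$. Then $|y'|\ll\eta$, so $R$ is bounded. Also $(R-A^j)y\in\frac12\Mat_2(\bZ)$. So $R\in\frac12\Mat_2(\bZ)$, and $R$ is integral if $\nu=0$. Thus $R$ lies in a fixed finite set of nonzero matrices. In particular there are boundedly many such values $b'$, and they satisfy $|b'|\asymp|y'|^4\gg\eta^4$. Moreover,
\[b'-b=Q(y_\tau),\qquad\text{where }Q=\kappa_\nu(N\circ R)^2-N^2,\]
and $Q$ belongs to a fixed finite set of real binary quartic forms.

Suppose $Q=0$. Then $\kappa_\nu=1$, so $\nu=0$ and $R\in\cO$. Since $A^{-j}R$ fixes the asymmetric point $y$, we have $R\in\cO_0$. Since $y'=Ry$ is balanced, $R=\pm A^{j_0}$. Therefore $j\equiv j_0\bmod n$.

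We now choose $\tau$. The zeros of the nonzero forms $Q$ make up a fixed finite set $\Xi\subset\bP^1(\bC)$. Fix $\#\Xi+1$ values of $\tau$ in our disc, independently of $x$ and $n$. Because $|y|\,|y^{-1}|=O(1)$, the corresponding points $[y_\tau]\in\bP^1(\bC)$ are at mutual distance $\gg1$. So one of them is at distance $\gg1$ from $\Xi$. For that $\tau$ we have $|b'-b|\gg\eta^4$ for every passage with $j\not\equiv j_0\bmod n$.

By Lemma \ref{far}, $x^*$ has no passage with $|b'|\le4|b|$. Its period divides $n$, and is at least $3$ because $[\Lambda(x^*):\bZ^2]$ is large. Now apply Theorem \ref{flip} to $\Omega=\{y,x^*\}$. Only finitely many values of $\tau$ occur, so one lower bound on $n$ suffices for all $x$.
\end{proof}

\section{Generic Wehler Surfaces}\label{generic}

In this section $n$ is large. We show that $\cG$ is transitive on $P_n$, then that it is primitive on the $n$-cycles, and then we prove Theorem \ref{main}.

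\begin{proposition}\label{transitive}
The group generated by $\cA$ and the stabilizer of $x^*$ in $\cG$ is transitive on $P_n$.
\end{proposition}

\begin{proof}
Let $x\in P_n$ have type $\theta$. By Lemma \ref{asymmetric}(1) we may assume that $x$ is asymmetric. Lemma \ref{affine} and Proposition \ref{reduce} move it to a point $x'$ of type $-\theta$ with
\begin{equation}\label{newlattice}
\Lambda(x')=(A^n+\theta)^{-1}\big((A^n-\theta)\Lambda(x)+(A^n+\theta)\bZ^2\big).
\end{equation}
This lattice contains $2(A^n+\theta)^{-1}\bZ^2$.

So we may start again from a point to which Lemma \ref{asymmetric}(2) applies, and assume that $x$ is asymmetric with $\Lambda(x)\supseteq\frac12\bZ^2$. The matrices $\frac12(A^n-\theta)$ and $\frac12(A^n+\theta)$ differ by $\pm1$, so \eqref{newlattice} now shows that $x'$ is full. Repeating this step once more if necessary, we reach a full point of type $-1$. All such points lie in the $\cA$-orbit of $x^*$.
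\end{proof}

Put $B=(A^n-1)/2$, and define
\[z=(A^n+1)^{-1}=\tfrac12(B+1)^{-1},\qquad z'=(A^n-1)^{-1}=\tfrac12B^{-1}.\]
Let $t$ be the element of Proposition \ref{small} for $M_0=1$, so that $\cM=\cO$. It exchanges $z$ and $z'$ and moves at most $12$ cycles. Since $RAR^{-1}=\pm A^{\pm1}$ for $R\in\cO$, the set of points it moves is $\cO z\cup\cO z'$.

We regard $\GL_2(\bZ_p)$ as a factor of $\GL_2(\hat\bZ)$, acting on the $p$-primary part of a torsion point. For an integer matrix $D$, let
\[H_p(D)=\GL_2(\bZ_p)\cap(1+D\Mat_2(\bZ_p)).\]

\begin{lemma}\label{generate}
\leavevmode
\begin{enumerate}
\item For each prime $p$, the groups $H_p(B)$ and $H_p(B+1)$ generate $\GL_2(\bZ_p)$.
\item Let $D\in\Mat_2(\F_2)$. The matrices $M$ for which $1+DM$ is invertible span a hyperplane if $D$ has rank one, and all of $\Mat_2(\F_2)$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear if $B$ or $B+1$ is invertible modulo $p$. Otherwise $B$ has the distinct eigenvalues $0,-1$ modulo $p$, and is diagonalizable over $\bZ_p$. In an eigenbasis, one of the two groups contains all invertible matrices with first row $(1,0)$. The other contains all those with second row $(0,1)$. Together these generate $\GL_2(\bZ_p)$.

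In (2), the case $D=0$ is clear. If $D$ has rank one, then $\det(1+DM)=1+\operatorname{tr}(DM)$. If $D$ is invertible, use the fact that the matrices $\gamma-1$, for $\gamma\in\GL_2(\F_2)$, span $\Mat_2(\F_2)$.
\end{proof}

\begin{proposition}\label{primitive}
The group $\cG$ is primitive on the $n$-cycles.
\end{proposition}

\begin{proof}
Write $[x]$ for the cycle of $x$. Let $\Delta$ be a block containing $[z]$ with $\#\Delta>1$, and let $H$ be its stabilizer in $\cG$. Any element that fixes a member of $\Delta$ lies in $H$.

We first claim that $[Rz']\in\Delta$ for some $R\in\cO$. Suppose not. Then $t\notin H$, so $t$ moves every member of $\Delta$. Thus every member has the form $[Rz]$ with $R\in\cO$. Choose one with $R\notin\cO_0$, so that $R+1\not\equiv0\bmod2$. For $\gamma=1+(B+1)M\in\GL_2(\bZ_2)$, the map $x\mapsto x\gamma+M/2$ fixes $z$ and sends $Rz$ to $Rz+(R+1)M/2$. The matrices $M$ with $(R+1)M\equiv0\bmod2$ form a space of dimension at most two. So by Lemma \ref{generate}(2), $\Delta$ contains $[Rz+\nu]$ for some node $\nu\ne0$. It follows that $z+R^{-1}\nu=R'z$ for some $R'\in\cO$. Then $2(R'-1)z$ is integral, and Lemma \ref{congruence}(2) gives $R'z=\pm z$. This is impossible, as $\nu\ne0$ and $4z\ne0$. The claim is proved.

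For odd $p$, the group $H_p(B+1)$ fixes $z$ and the group $H_p(B)$ fixes $Rz'$. So $\GL_2(\bZ_p)\subseteq H$ by Lemma \ref{generate}(1). Over $\bZ_2$, the matrix $A^n+1$ is an invertible matrix times $2$ if $n$ is even, and times $A+1$ if $n$ is odd. So the odd part of the order of $z$ is $\gg\lambda^{n/2}$. Applying scalar matrices to $z$, we see that $\#\Delta>12$. Hence $t\in H$ and $[z']\in\Delta$.

Next we show that $H$ contains every translation by a node. For $\gamma=1+B(B+1)M\in\GL_2(\bZ_2)$, the maps
\[x\mapsto x\gamma+BM/2\qquad\text{and}\qquad x\mapsto x\gamma+(B+1)M/2\]
fix $z$ and $z'$ respectively. So $H$ contains the translation by $M/2$. By Lemma \ref{generate}(2), these translations generate $V$ unless $B(B+1)$ has rank one modulo $2$, in which case they generate a hyperplane. In that case one of $B$, $B+1$ is invertible modulo $2$, by the Cayley--Hamilton theorem. So the $2$-primary part of $z'$ or of $z$ is a node, and every $\gamma\in\GL_2(\bZ_2)$ is the linear part of an element of $\cA\cap H$. The translations in $H$ then form a right ideal of $\Mat_2(\F_2)$. A right ideal has even dimension, so we again get all of $V$.

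Finally, $H_2(B+1)$ and $H_2(B)$ move $z$ and $z'$, respectively, by nodes. So both lie in $H$, and hence $\cA\subseteq H$. Since $z$ is full, $[x^*]\in\Delta$, and $H$ contains the stabilizer of $x^*$. By Proposition \ref{transitive}, $\Delta$ contains every $n$-cycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{primitive}, and Lemma \ref{jordan} applied to $t$, the image of $\cG$ in $\Sym(r_n)$ contains $\Alt(r_n)$.

Let $\pi=\lim_m B^{m!}\in\Mat_2(\hat\bZ)$. This is an idempotent commuting with $A$. The matrix $B$ is invertible on its image, and $B+1$ is invertible on its kernel. Put $\gamma=\pi A+1-\pi\in\GL_2(\hat\bZ)$. The matrices
\[z'\gamma-z'=B^{-1}\pi\cdot\tfrac12(A-1),\qquad z\gamma-Az=(B+1)^{-1}(1-\pi)\cdot\tfrac12(1-A)\]
are integral. So $\gamma$ fixes the cycle of $z'$ pointwise and rotates the cycle of $z$ by one step.

Lemma \ref{wreath} now applies to the image of $\cG$ in $W_n$. It shows that the normal closure of $t$ in $\cG$ induces every element of $W_n'$ on $P_n$. This normal closure lies in $\cG^\geo$ and is trivial on $P_3\cup\dots\cup P_{n-1}$. So it is contained in $\Gal(L_n/L_{n-1})$, for every field $k$ of characteristic $0$.
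\end{proof}

\section{The Case $f=\sigma_3\sigma_2\sigma_1$}\label{case}

The word $\sigma_3\sigma_2\sigma_1$ is not a proper power, and its inverse is not one of its cyclic permutations. So it is admissible. To improve Theorem \ref{main} in this case, we need an odd permutation of the $n$-cycles that is trivial on lower periods.

\begin{proof}[Proof of Theorem \ref{standard}]
By \eqref{matrices} we may take
\[A=\begin{pmatrix}1&2\\2&3\end{pmatrix}=\begin{pmatrix}0&1\\1&1\end{pmatrix}^3.\]
Identify $(a,b)\in\bZ^2$ with $a+b\varphi$, where $\varphi=(1+\sqrt5)/2$. Then $A$ is multiplication by $\varphi^3$, and we may take $N$ to be the norm form $a^2+ab-b^2$.

Apply Proposition \ref{small} with $M_0=\diag(1,0)$. The set $\cM$ consists of the matrices whose second column is zero and whose first column is a unit $\pm\varphi^l$. So $e=3$. We obtain an element of $\Gal(L_n/L_{n-1})\cap W_n^0$ that acts on the cycles as a product of three transpositions. Together with $W_n'$, it generates $W_n^0$.

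It follows that the image of the Galois group in $\prod_{m=3}^n\Sym(r_m)$ has index bounded independently of $n$. So the image in the infinite product is open.
\end{proof}

\section{Applications}\label{applications}

Let $f$ be admissible, and fix $n_1\ge n_0$.

\subsection{Surfaces over Number Fields}

\begin{corollary}
Let $k$ be a number field. There is a Zariski dense set of smooth Wehler surfaces over $k$ with the following property. For $n_0\le n\le n_1$, the Galois group of the points of exact period $n$ contains $W_n'$. In particular, each such point has degree $nr_n$ over $k$, where $nr_n\sim\lambda^{2n}$.
\end{corollary}

\begin{proof}
Restrict to a dense open subset of $\cB$ over which the surfaces are smooth, and over which $\cY_n$ is finite, \'etale and equal to the locus of points of exact period $n$ for $3\le n\le n_1$. By Hilbert's irreducibility theorem \cite{FJ}, the group $\Gal(L_{n_1}/k(\mathbf c))$ is preserved by a Zariski dense set of specializations in $k^{27}$. Now apply Theorem \ref{main}.
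\end{proof}

\subsection{Cycles over $\F_q$}

De Faria and Hutz \cite{FH} studied cycle lengths over finite fields for Wehler's surfaces in $\bP^2\times\bP^2$, where the automorphism is a product of two involutions. For admissible $f$, our results show that cycles of fixed large length have the statistics of a random permutation, up to a high moment. For $X\in\cB(\F_q)$, let $c_n(X)$ be the number of $n$-cycles of $f$ on $X(\F_q)$. Write $(c)_m=c(c-1)\cdots(c-m+1)$.

\begin{theorem}
There are an integer $a\ge1$ and a dense open subscheme $\cB'$ of $\cB$ over $\bZ[1/a]$ with the following property. Let $0\le m_n\le r_n-2$ for $n_0\le n\le n_1$. Then, as $q\to\infty$ through prime powers coprime to $a$,
\[\frac1{\#\cB'(\F_q)}\sum_{X\in\cB'(\F_q)}\ \prod_{n=n_0}^{n_1}(c_n(X))_{m_n}=\prod_{n=n_0}^{n_1}n^{-m_n}+O(q^{-1/2}).\]
The implied constant depends only on $f$ and $n_1$.
\end{theorem}

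The main terms are the factorial moments of independent Poisson variables with means $1/n$.

\begin{proof}
Choose $a$ and $\cB'$ so that, for each $n$ in the given range, the points of exact period $n$ form a finite \'etale cover of $\cB'$. Let $\mathcal Z\to\cB'$ parametrize a surface together with, for each $n$, an ordered list of $m_n$ points of exact period $n$ lying in distinct cycles. The group $W_n'$ is transitive on such lists. Applying Theorem \ref{main} with $k=\overline\bQ$ to one period after another shows that $\mathcal Z$ is geometrically irreducible in characteristic $0$. After enlarging $a$, the same holds in every characteristic not dividing $a$. The Lang--Weil estimate \cite{LW} gives
\[\#\mathcal Z(\F_q)=(1+O(q^{-1/2}))\,\#\cB'(\F_q).\]
The number of $\F_q$-points of $\mathcal Z$ over $X$ is $\prod_nn^{m_n}(c_n(X))_{m_n}$, and the formula follows.
\end{proof}

\begin{thebibliography}{99}

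\bibitem{survey} R.~Benedetto, P.~Ingram, R.~Jones, M.~Manes, J.~H. Silverman, and T.~J. Tucker, \emph{Current trends and open problems in arithmetic dynamics}, Bull. Amer. Math. Soc. \textbf{56} (2019), 611--685.

\bibitem{Bousch} T.~Bousch, \emph{Sur quelques probl\`emes de dynamique holomorphe}, Ph.D. thesis, Universit\'e de Paris-Sud, 1992.

\bibitem{Cantat} S.~Cantat, \emph{Bers and H\'enon, Painlev\'e and Schr\"odinger}, Duke Math. J. \textbf{149} (2009).

\bibitem{CD} S.~Cantat and R.~Dujardin, \emph{Finite orbits for large groups of automorphisms of projective surfaces}, arXiv:2012.01762.

\bibitem{DG} D.~Damanik and A.~Gorodetski, \emph{Hyperbolicity of the trace map for the weakly coupled Fibonacci Hamiltonian}, Nonlinearity \textbf{22} (2009).

\bibitem{DM} J.~D. Dixon and B.~Mortimer, \emph{Permutation groups}, Graduate Texts in Mathematics 163, Springer, 1996.

\bibitem{Fak} N.~Fakhruddin, \emph{The algebraic dynamics of generic endomorphisms of $\bP^n$}, Algebra Number Theory \textbf{8} (2014).

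\bibitem{FH} J.~A. de Faria and B.~Hutz, \emph{Combinatorics of cycle lengths on Wehler K3 surfaces over finite fields}, arXiv:1309.6598.

\bibitem{FGGL} D.~Festi, A.~Garbagnati, B.~van Geemen, and R.~van Luijk, \emph{The Cayley--Oguiso automorphism of positive entropy on a K3 surface}, arXiv:1208.1016.

\bibitem{FJ} M.~D. Fried and M.~Jarden, \emph{Field arithmetic}, 3rd ed., Springer, 2008.

\bibitem{GT} I.~Gorbovickis and J.~Taflin, \emph{Independence of multipliers in several variables complex dynamics}, arXiv:2411.12856.

\bibitem{Juul} J.~Juul, \emph{Iterates of generic polynomials and generic rational functions}, Trans. Amer. Math. Soc. \textbf{371} (2019).

\bibitem{Lang} S.~Lang, \emph{Elliptic functions}, 2nd ed., Graduate Texts in Mathematics 112, Springer, 1987.

\bibitem{LW} S.~Lang and A.~Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. \textbf{76} (1954), 819--827.

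\bibitem{Morton} P.~Morton, \emph{Galois groups of periodic points}, J. Algebra \textbf{201} (1998).

\bibitem{Schleicher} D.~Schleicher, \emph{Internal addresses of the Mandelbrot set and Galois groups of polynomials}, Arnold Math. J. \textbf{3} (2017).

\bibitem{Semaev} I.~Semaev, \emph{Summation polynomials and the discrete logarithm problem on elliptic curves}, Cryptology ePrint Archive, Report 2004/031.

\bibitem{Silverman} J.~H. Silverman, \emph{Rational points on K3 surfaces: a new canonical height}, Invent. Math. \textbf{105} (1991), 347--373.

\end{thebibliography}

\end{document}
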